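\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathrm{E}}
\newcommand{\KTZero}{$\text{KT}_0$}
\newcommand{\KTOne}{$\text{KT}_1$}
\newcommand{\tO}{\tilde{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\Cons}{\operatorname{Cons}}

\title{Tight Message Bounds for Wake-Up, and Lower Bounds\\ for BFS and MIS, in the \KTOne{} CONGEST Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines, up to polylogarithmic factors, how many messages it takes to wake up a network whose nodes know the identifiers of their neighbors and exchange messages of $O(\log n)$ bits (the \emph{\KTOne{} CONGEST model}). If all $n$ nodes start together, graph sketches yield a spanning tree with $\tO(n)$ messages. If an adversary decides which nodes start, and the others sleep until they receive a message, the worst-case message complexity was only known to lie between $\Omega(n)$ and $O(n^2)$.

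Our algorithm is based on the \emph{danner} construction of Gmyr and Pandurangan (DISC 2018), in which a few random centers dominate all nodes of high degree. We grow this structure from a single node and store reusable sketches at the centers, so that finding one more sleeping node costs $\tO(\sqrt n)$ messages. We then prove a matching lower bound, which also applies to several problems in which all nodes start together. We show the following results.
\begin{enumerate}
\item \textbf{Wake-Up, Broadcast, Leader Election, and MST.} Under adversarial wake-up, these problems can be solved with $\tO(n^{3/2})$ messages with high probability, even in asynchronous networks. They require $\Omega(n^{3/2}/\log n)$ messages.
\item \textbf{Breadth-First Search.} Constructing a BFS tree requires $\Omega(n^{3/2}/\log n)$ messages, even if all nodes start together. This answers a question of Dufoulon et al.\ (OPODIS 2024).
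\item \textbf{MIS, Maximal Matching, and Vertex Cover.} The same lower bound holds for maximal independent set, for maximal matching, and for any constant-factor approximation of minimum vertex cover. This rules out the $\tO(n)$-message MIS algorithm asked for by Pai et al.\ (PODC 2021).
\end{enumerate}
The lower bounds hold on graphs of constant diameter, for all randomized algorithms that are asynchronous or run for polynomially many rounds. The algorithms need not be comparison-based.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper studies the communication cost of starting a distributed computation. The nodes of a large network rarely begin an algorithm at the same moment. Typically a few nodes observe an event, and all others stay idle until they are contacted. The task of reaching every node from such a start is the \emph{wake-up problem}. It is implicit in broadcast, leader election, and the construction of a spanning tree (ST) or minimum spanning tree (MST). Flooding solves it with $O(m)$ messages in a network with $n$ nodes and $m$ edges.

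Whether flooding can be beaten depends on what the nodes know initially. In the \textbf{\KTZero{}} model a node knows nothing about its neighbors, and $\Omega(m)$ messages are necessary~\cite{KPPRT15}. In the \textbf{\KTOne{}} model a node knows the identifiers of its neighbors. With messages of $O(\log n)$ bits (the CONGEST model), the $\Omega(m)$ bound persists for algorithms that only compare identifiers~\cite{AGPV90}. However, King, Kutten, and Thorup~\cite{KKT15} showed that hashing the identifiers gives an MST with $\tO(n)$ messages.\footnote{We write $\tO$ and $\tilde\Theta$ for bounds that ignore factors polylogarithmic in $n$.} Gmyr and Pandurangan~\cite{GP18} and Ghaffari and Kuhn~\cite{GK18} obtained faster algorithms that use more messages, and Mashreghi and King~\cite{MK18} gave an asynchronous algorithm with $\tO(n^{3/2})$ messages. Here it is important to separate two assumptions.
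\begin{itemize}
\item \textbf{Simultaneous start:} Every node is awake from the beginning. A node that is hard to find can announce itself.
\item \textbf{Adversarial wake-up:} An adversary wakes some nodes, possibly only one. Every other node is silent until a message reaches it.
\end{itemize}
The sketch-based algorithms above assume a simultaneous start. Robinson and Tan~\cite{RT24} observed that the algorithm of~\cite{MK18} fails under adversarial wake-up, and they pointed to the complexity of wake-up in the \KTOne{} model as unresolved. They showed that $O(n\log n)$ messages suffice if messages may be arbitrarily long (the LOCAL model). For short messages, to our knowledge, no algorithm with $O(n^{2-\epsilon})$ messages on all graphs was known, and no superlinear lower bound was known for algorithms that may take polynomial time.

\emph{The question behind this work is how many short messages are needed to wake up a network in the \KTOne{} model.} Answering it requires a lower bound that holds against hashing and sketching. The absence of such bounds has also left basic questions open under a simultaneous start. Dufoulon, Pandurangan, Robinson, and Scquizzato~\cite{DPRS24} ask whether a breadth-first search (BFS) tree can be built with $\tO(n)$ messages in polynomially many rounds; see also~\cite{DMP26}. Pai, Pandurangan, Pemmaraju, and Robinson~\cite{PPPR21} ask whether symmetry breaking problems such as maximal independent set (MIS) can be solved with $\tO(n)$, or at least $o(m)$, messages.

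\subsection{Our Contributions and Comparison with Related Work}\label{sec:results}

We show that the randomized message complexity of wake-up in the \KTOne{} CONGEST model is $\tilde\Theta(n^{3/2})$. Our lower bounds apply to Monte Carlo algorithms with success probability $2/3$ that are either asynchronous or run for $\poly(n)$ rounds. Some limit on the number of rounds is necessary, because with a simultaneous start and exponentially many rounds every graph problem can be solved with $\tO(n)$ messages~\cite{Rob21}.

\begin{enumerate}
\item \textbf{Wake-Up, Broadcast, Leader Election, ST, and MST.}
We give an asynchronous algorithm for adversarial wake-up that solves these problems with $\tO(n^{3/2})$ messages with high probability (Theorem~\ref{thm:wakeUpper}). The adversary may see all random bits. This attains the message bound of~\cite{MK18}, up to polylogarithmic factors, without the assumption that all nodes are awake.

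We also show that $\Omega(n^{3/2}/\log n)$ messages are necessary, even with one initially awake node and a global clock (Theorem~\ref{thm:wakeLower}). The closest earlier result is an $\Omega(n^{1+1/k})$ bound for algorithms that finish in $k+1$ time units, where $3\le k=o(\log n)$~\cite{RT24}. That bound holds in the LOCAL model too, but it does not apply to slower algorithms. Comparing our bound with~\cite{KKT15} and~\cite{RT24} shows that either a simultaneous synchronous start or long messages save a factor of $\tilde\Theta(\sqrt n)$.

\item \textbf{Breadth-First Search.}
Computing a BFS tree, or only the distances from a given root, requires $\Omega(n^{3/2}/\log n)$ messages under a simultaneous start (Theorem~\ref{thm:bfs}). So the answer to the question of~\cite{DPRS24} is no, and BFS is polynomially more expensive than MST in this model.

\item \textbf{MIS, Maximal Matching, and Vertex Cover.}
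MIS, maximal matching, and every constant-factor approximation of minimum vertex cover require $\Omega(n^{3/2}/\log n)$ messages under a simultaneous start (Theorem~\ref{thm:mis}). In the \KTOne{} model, quadratic lower bounds for these problems were known for comparison-based algorithms~\cite{PPPR21,DPPPR24}. For unrestricted algorithms, the best lower bound for MIS was $\Omega(n)$~\cite{PPPR21}.
\end{enumerate}
We do not claim that the bounds in the last two items are tight. We also do not optimize the running time or the local computation of our algorithm.

\subsection{High-Level Overview of Approach}\label{sec:overview}

\noindent\textbf{Danner.}
Gmyr and Pandurangan~\cite{GP18} construct a sparse spanning subgraph of small diameter, which they call a \emph{danner}. For the parameters relevant here, $\tO(\sqrt n)$ random nodes become \emph{centers}. Every node of degree at least $\sqrt n$ attaches to a center, and every other node announces itself to all its neighbors. The resulting clusters are merged into \emph{fragments} along edges found by the sketching procedure FindAny of~\cite{KKT15}. Their key observation is that a fragment is dominated by its centers, so its diameter stays $\tO(\sqrt n)$ however the merges go. They use this to save time. We use it to save messages: a fragment is held together by a \emph{backbone} of $\tO(\sqrt n)$ nodes, so any data stored at its centers can be aggregated with $\tO(\sqrt n)$ messages.

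\medskip\noindent\textbf{Growing a Danner.}
A sleeping node of low degree cannot announce itself. If a dense fragment has $\Omega(n)$ sleeping leaves, then finding them one at a time with FindAny costs about $n^2$ messages. We therefore let each node hand a sketch of $\tO(\sqrt n)$ words to its center once, and we search on the backbone only.

The stored sketch must survive $\Omega(n)$ adaptive searches. It is a table with about $\sqrt n$ rows and $\sqrt n$ columns, in which the row of an edge is determined by one endpoint and the column by the other. A node touches only one row and one column, while the table has room for about $n$ edges. With suitable subsampling, polylogarithmically many tables reveal an edge of every cut that can arise, provided the cut has maximum degree about $\sqrt n$. Random probing and flooding by the centers enforce this degree bound for the edges that lead to sleeping nodes. If the tables fail, then many edges lead to other fragments. In that case we can afford FindAny, since there are only $\tO(\sqrt n)$ merges.

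\medskip\noindent\textbf{Lower Bound.}
The dense fragment with sleeping leaves is also the hard instance. We hide a random matching among the random edges of a set of \emph{mask} nodes. A node sees its neighbors but does not know which of them are masks. The difficulty in the proof is that every edge is known to two nodes, which is the very feature that sketches exploit.

Suppose that the average node exchanges far fewer than $\sqrt n$ bits. We choose a random set $K$ of about $\sqrt n$ masks and fix the edges of all other masks. The nodes of $K$ send far fewer than $n$ bits in total, so we can afford to enumerate their messages. Once these messages are fixed, the edges to $K$ act as private noise at their other endpoints. We show that, under this noise, the messages of a typical node are also consistent with its having one more neighbor. Hence each correct execution is consistent with many larger matchings, and counting shows that there are not enough inputs for this.

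\subsection{Other Related Work}\label{sec:related}

Izumi, Kitamura, and Masuzawa~\cite{IKM26} recently improved the time-message trade-offs of~\cite{GP18,GK18} under a simultaneous start. Like us, they control a random edge sample by a union bound over pairs of small node sets. Graph sketches are due to Ahn, Guha, and McGregor~\cite{AGM12}. Dasarathy et al.~\cite{DSBN13} used sketches with a row-and-column (tensor product) structure to recover matrices whose nonzero entries are spread out; Lemma~\ref{lem:grid} is an expansion statement of the same kind as theirs. Turning a serial traversal into an election algorithm is an idea of Korach, Kutten, and Moran~\cite{KKM90}.

Superlinear lower bounds for unrestricted \KTOne{} CONGEST algorithms are known for fast spanner constructions~\cite{Rob21}, and for several NP-hard optimization problems through two-party reductions~\cite{DPPPR24}. In contrast, two parties that split the nodes can compute a BFS tree or an MIS with $\tO(n)$ bits. The known methods for many parties with private channels~\cite{PVZ12,BEOPV13} use inputs that are independent after suitable conditioning, and they do not directly handle shared edges. For shared edges, Assadi, Kol, and Oshman~\cite{AKO20} and Assadi, Kol, and Zhang~\cite{AKZ22} proved lower bounds for MIS and matching on a blackboard with few rounds. Our hard instances resemble theirs in that a node cannot tell which of its edges matter, and our reduction to MIS uses the two-copy construction of~\cite{AKO20}. Finally, an $\Omega(n^{3/2})$ bound for wake-up was derived from query complexity in a different model, namely quantum routing~\cite{RT26}.

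\section{Preliminaries}\label{sec:prelim}

This section fixes the notation and the model, and it collects the standard tools that our algorithm uses.

\subsection{Notation and Definitions}\label{sec:definitions}

We write $[a]=\{1,\dots,a\}$, and $\log$ has base $2$. The network is a connected graph $G=(V,E)$ with $n$ nodes, and we identify nodes with their identifiers. For $A,B\subseteq V$, let $E(A,B)$ be the set of edges with one endpoint in $A$ and the other in $B$. The \emph{name} of an edge $\{x,y\}$ with $x<y$ is the concatenation of $x$ and $y$, a nonzero bit string of fixed length. The \emph{maximum degree} of an edge set is the largest number of its edges that share a node. A \emph{tour} of a tree is a depth-first traversal by a single token.

\subsection{Model}\label{sec:model}

The nodes have distinct identifiers from $[U]$, where $n\le U\le\poly(n)$ and $U\ge2$. Each node knows $U$, its own identifier, and the identifiers of its neighbors. A message has $O(\log U)$ bits and travels along one edge. Nodes have private random bits. As usual in this model, local computation is free. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $U^{-a}$, where the constant $a$ can be made arbitrarily large. Throughout, $c$ is a constant that is sufficiently large in terms of $a$.

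In the \emph{synchronous} model the computation proceeds in rounds. In the \emph{asynchronous} model an adversary delays each message by a finite amount, and a node acts only when it wakes up or receives a message. Under \emph{adversarial wake-up} the adversary wakes a nonempty set of nodes at times of its choice, and any other node wakes up when it first receives a message. The wake-up problem is solved when all nodes are awake. In broadcast, leader election, ST, and MST every node must produce an output, so these problems include wake-up.

For the lower bounds we allow more: the nodes know $n$, the identifiers come from $[2n]$, and there are shared random bits and, in the synchronous case, a global clock. An \emph{$(M,T)$-algorithm} is a synchronous algorithm that, on every $n$-node network, with probability at least $2/3$ solves its problem within $T$ rounds and $M$ messages. An asynchronous algorithm that succeeds within $M$ messages with probability $2/3$ yields an $(M,M+1)$-algorithm. To see this, let all delays be one and let all adversarial wake-ups happen at the start; then nothing happens after the first round without messages.

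\subsection{Underlying Algorithms}\label{sec:tools}

The first tool is the sampling step inside FindAny~\cite{KKT15}, stated for arbitrary vectors.

\begin{lemma}\label{lem:sample}
Let each node of a rooted tree $H$ hold a vector of $\poly(U)$ strings of $O(\log U)$ bits, and let $y$ be the entrywise XOR of these vectors. There is an algorithm \emph{Sample} that uses $\tO(1)$ tours of $H$ and gives the root a list of $O(\log^2U)$ strings with the following property. If $y\ne0$ and $I$ is a fixed set consisting of at least a $1/101$ fraction of the nonzero positions of $y$, then the list contains $y_i$ for some $i\in I$, w.h.p.
\end{lemma}
\begin{proof}
For a given $j$, the root draws a pairwise independent hash function that selects each position with probability $2^{-j}$. In one tour it collects the XOR of all selected entries. Let $y$ have $z$ nonzero positions, and consider the $j$ with $1/(4z)<2^{-j}\le1/(2z)$. A given nonzero position is the only selected nonzero position with probability at least $2^{-j}(1-z2^{-j})\ge1/(8z)$. These events are disjoint, so the tour returns $y_i$ for some $i\in I$ with probability at least $1/808$. The root makes $O(\log U)$ independent trials for each of the $O(\log U)$ possible values of $j$.
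\end{proof}

The second tool is the existence of lossless expanders (see, e.g.,~\cite{CRVW02}).

\begin{lemma}\label{lem:expander}
Let $\kappa\ge1$ be an integer, $w=600\kappa$, and $\rho=\lceil200\log U\rceil$. There are functions $h_1,\dots,h_\rho\colon[U]\to[w]$ such that $\frac1\rho\sum_i|h_i(Y)|\ge0.99|Y|$ for all $Y\subseteq[U]$ with $|Y|\le\kappa$.
\end{lemma}
\begin{proof}
Choose the functions at random, fix $Y$ of size $z\in[\kappa]$, and reveal the $\rho z$ values on $Y$ one by one. Each repeats an earlier value of the same function with probability at most $1/600$. So the probability of at least $\rho z/100$ repetitions is at most $(e/6)^{\rho z/100}<U^{-2z}$. The sum of this probability over all $Y$ is less than $\sum_{z\ge1}U^{-z}\le1$.
\end{proof}

The third tool is an edge sample that works for many cuts at once. Fix $2\le s\le2U$, and let $\lambda=\lceil cs\log U\rceil$ and $j^*=\lceil2\log U\rceil$. A \emph{sample system} is a sequence $P_0,\dots,P_{j^*}$ of sets of pairs from $[U]$, where $P_0$ contains all pairs. It is \emph{accurate} for $G$ if
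\begin{equation}\label{eq:accurate}
2^{-j-1}|X|-\lambda\;\le\;|X\cap P_j|\;\le\;2^{-j+1}|X|+\lambda
\end{equation}
for all $j$ and all $X$ of the form $E(A,B)$ or $E(A,V\setminus B)$ with $|A|,|B|\le s$. We shorten its description by the argument of Newman~\cite{New91}.

\begin{lemma}\label{lem:system}
There is a list of $\poly(U)$ sample systems, depending only on $U$ and $s$, such that for every $G$ a uniformly random entry is accurate for $G$, w.h.p.
\end{lemma}
\begin{proof}
Put each pair into $P_j$ independently with probability $2^{-j}$. Let $\xi=|X\cap P_j|$ and $\mu=2^{-j}|X|$. We have $\E[2^{\xi}]\le e^{\mu}$ and $\E[2^{-\xi}]\le e^{-\mu/2}$. By Markov's inequality, each side of~\eqref{eq:accurate} fails with probability at most $2^{-\lambda}$. There are at most $2(U+1)^{2s}$ sets $X$, so for large $c$ the system is inaccurate for a fixed $G$ with probability at most $U^{-a}$.

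Now draw $U^{2a+2}$ systems independently. By Hoeffding's inequality, more than a $2U^{-a}$ fraction of them is inaccurate for $G$ with probability at most $\exp(-2U^2)$. There are at most $2^{U^2}$ graphs with identifiers from $[U]$, so some list works for all of them.
\end{proof}

All nodes obtain the same functions and the same list without communication, by searching exhaustively for the lexicographically first valid choice. Finally, we use the following result of Mashreghi and King.

\begin{theorem}[\cite{MK18}]\label{thm:mk}
In the asynchronous \KTOne{} CONGEST model with edge weights from $[\poly(n)]$, if all nodes are awake, know $n$, and are given a rooted spanning tree, then an MST can be computed with $\tO(n)$ messages, w.h.p.
\end{theorem}

\section{Growing a Danner from a Single Node}\label{sec:explore}

Algorithm~\ref{alg:explore} is started by a root $r$ with a target $s$, where $2\le s\le2U$. Its goal is to visit $\min\{s,n\}$ nodes with $\tO(s^{3/2})$ messages. The algorithm is serial: all communication is carried by one token, which also counts the visited nodes. With $\lambda$ as in Section~\ref{sec:tools}, the parameters are
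\[
k=\lceil\sqrt s\,\rceil,\qquad p=\min\{1,(c\ln U)/k\},\qquad q=\lceil ck\ln U\rceil,\qquad\kappa=\lceil\sqrt{401\lambda}\,\rceil .
\]
Let $h_1,\dots,h_\rho\colon[U]\to[w]$ be the functions of Lemma~\ref{lem:expander} for this $\kappa$. Note that $k\le\kappa$ and $w=\tO(\sqrt s)$.

\medskip\noindent\textbf{Probes and fragments.}
Initially only $r$ is \emph{visited}. A node $u$ \emph{probes} a neighbor $v$ by sending the token to $v$ and back. If $v$ was not yet visited, we call it \emph{new}; it becomes visited and is made a child of $u$ in the \emph{exploration tree}. When a node (including $r$) becomes visited, it becomes a \emph{center} with probability $p$. The reply to a probe states whether $v$ was new and whether it is a center.

Each visited node is processed once, after which it is permanently \emph{closed} or \emph{open}. Centers become closed, and each open node joins an adjacent center. A center and the nodes that join it form a star, called a \emph{cluster}. A \emph{fragment} is a tree that consists of clusters connected by \emph{merging edges} between open nodes. Every cluster starts as an \emph{unfinished} fragment of its own. A fragment is rooted at one of its centers, whose identifier is known to all its nodes. Its \emph{backbone} is the subtree induced by its centers and the endpoints of its merging edges.

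For a fragment $F$, let $A(F)$ be its set of open nodes. Let $X_0(F)$ be the set of edges from $A(F)$ to unvisited nodes, and let $X_1(F)$ be the set of edges from $A(F)$ to open nodes outside $F$. We put $X(F)=X_0(F)\cup X_1(F)$.

\medskip\noindent\textbf{Tables.}
An edge at an open node is \emph{live} if its other endpoint has not announced that it is closed. For each triple $(j,i,i')\in\{0,\dots,j^*\}\times[\rho]^2$, each open node has a $w\times w$ \emph{table}. An edge $\{x,y\}\in P_j$ with $x<y$ belongs to the cell $(h_i(x),h_{i'}(y))$. A cell holds the XOR of the names of the node's live edges that belong to it. There are $O(\log^3U)$ triples. The edges of one node lie in one row and one column, so each of its tables has at most $2w$ nonzero cells.

For each triple, a center stores the XOR of the tables of the open nodes in its cluster. When an edge at an open node ceases to be live, that node sends the name of the edge to its center, which updates the stored tables.

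\begin{algorithm}[t]
The algorithm stops, and the token returns to $r$, as soon as $s$ nodes are visited.

\medskip
Procedure Process$(v)$:
\begin{enumerate}
\item[P1.] Node $v$ probes its neighbors in a uniformly random order. A center probes all of them. Any other node stops early once $q$ consecutive probes have found no new node.
\item[P2.] If $v$ has probed all its neighbors, it becomes closed and announces this to each of them. Otherwise it becomes open, joins a center that it has probed, and sends that center the nonzero cells of its tables.
\item[P3.] Node $v$ calls Process on each child that it acquired in P1, one after the other.
\end{enumerate}
Main algorithm:
\begin{enumerate}
\item The root draws a sample system from the list of Lemma~\ref{lem:system}, writes its index on the token, and calls Process$(r)$.
\item While a tour of the exploration tree finds an unfinished fragment $F$, repeat the following until $F$ is finished.
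\begin{enumerate}
\item For each triple, run Sample on the backbone of $F$ with the tables stored at the centers. If a returned string is the name of an edge in $X(F)$, select one such edge.
\item If no edge was selected, run Sample on all of $F$. Here the vector of an open node is indexed by pairs from $[U]$ and holds the names of its live edges. If a returned string is the name of an edge in $X_1(F)$, select one such edge.
\item If still no edge was selected, mark $F$ as finished. Otherwise let $\{u,v\}$ be the selected edge, with $u\in A(F)$, and let $u$ probe $v$. If $v$ is new, call Process$(v)$. If not, merge the fragment of $v$ into $F$ along $\{u,v\}$.
\end{enumerate}
\end{enumerate}
\caption{Explore$(r,s)$}
\label{alg:explore}
\end{algorithm}

In the calls of Sample, nodes for which no vector is specified hold the zero vector. In Step~2(a), a string is checked by $O(1)$ tours of the backbone. The centers know their clusters, so the token learns whether exactly one endpoint lies in $A(F)$. If so, the center of that endpoint asks it whether the pair is one of its live edges. In Step~2(b), a string is checked by a tour of the exploration tree.

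We now analyze the algorithm. At the start of each iteration of Steps~2(a)--(c), every visited node has been processed. Our first goal is to show that the centers are few, that they dominate the open nodes, and that the edges to unvisited nodes are spread out.

\begin{lemma}\label{lem:structure}
The following statements hold w.h.p.
\begin{enumerate}
\item[(i)] There are $O(k\log U)$ centers.
\item[(ii)] Every node that becomes open has probed a center.
\item[(iii)] At the start of every iteration, the set of edges between visited and unvisited nodes has maximum degree at most $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
At most $s$ center coins are flipped, each independently of the past, and $sp\le ck\ln U$. So (i) follows from a Chernoff bound.

For (ii), suppose that all center coins and all probing orders are drawn in advance. An open node has probed at least the first $q\ge k$ neighbors in its order. For a fixed node, the first $k$ neighbors include no center with probability $(1-p)^k\le U^{-c}$. We take a union bound over all nodes.

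For (iii), first fix a node $v$ and reveal the center coins as nodes are visited. The probability that $k$ neighbors of $v$ get visited and none of the first $k$ is a center is at most $(1-p)^k\le U^{-c}$. A processed center has no unvisited neighbor. Hence, w.h.p., at the start of an iteration every unvisited node has fewer than $k$ visited neighbors.

It remains to consider visited nodes. A closed node has no unvisited neighbor. Divide the probes in P1 into \emph{runs}, starting a run at the beginning of each call and after each new node. There are at most $2s$ runs. Suppose that the probing node has more than $k$ unvisited neighbors. Its next probe is uniform among the neighbors it has not yet probed, and at most $s$ of these are visited. So this probe finds a new node with probability at least $k/(k+s)\ge1/(2k)$. Therefore, a given run makes a node stop early with more than $k$ unvisited neighbors with probability at most $e^{-q/(2k)}\le U^{-c/2}$. We take a union bound over the runs and note that the set of unvisited nodes only shrinks.
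\end{proof}

The next lemma is our form of the relation between domination and diameter used in~\cite{GP18}.

\begin{lemma}\label{lem:backbone}
The backbone of a fragment with $z$ centers is a tree with fewer than $3z$ nodes.
\end{lemma}
\begin{proof}
The backbone arises from the fragment by deleting leaves. The fragment has $z-1$ merging edges, so the backbone has at most $z+2(z-1)$ nodes.
\end{proof}

Our next goal is to show that the stored tables remain useful throughout the execution. The following lemma holds for all edge sets at once. So it does not matter that the sets encountered by the algorithm depend on earlier searches.

\begin{lemma}\label{lem:grid}
Let $X$ be a set of at most $\kappa^2$ edges with maximum degree at most $\kappa$. There are $i,i'\in[\rho]$ such that the edges $\{x,y\}\in X$, written with $x<y$, occupy at least $0.97|X|$ distinct cells $(h_i(x),h_{i'}(y))$.
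\end{lemma}
\begin{proof}
Regard the edges as ordered pairs $(x,y)$. Sort them by $y$ and distribute them cyclically over $\kappa$ classes. Each class has at most $\kappa$ pairs, and their second coordinates are distinct.

Choose $i'$ uniformly. Say that $y$ is \emph{lost} in a set $Y\ni y$ if a smaller element of $Y$ has the same value under $h_{i'}$. By Lemma~\ref{lem:expander}, a set $Y$ with $|Y|\le\kappa$ loses at most $0.01|Y|$ elements in expectation. Discard $(x,y)$ if $y$ is lost among the second coordinates of its class, or if $y$ is lost in $\{y':(x,y')\in X\}$. We can fix $i'$ so that at most $0.02|X|$ pairs are discarded.

Consider the remaining pairs with $h_{i'}(y)=b$, for some $b\in[w]$. There is at most one from each class, so there are at most $\kappa$ of them. By the second rule, their first coordinates are distinct. For a uniform $i$, Lemma~\ref{lem:expander} shows that the expected number of cells they occupy in column $b$ is at least $0.99$ times their number. Summing over $b$, some $i$ gives at least $0.99\cdot0.98|X|\ge0.97|X|$ cells.
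\end{proof}

From now on we consider executions in which the sample system is accurate and the statements of Lemma~\ref{lem:structure} have held so far.

\begin{lemma}\label{lem:progress}
If $X(F)\ne\emptyset$ at the start of an iteration, then the iteration selects an edge, w.h.p.
\end{lemma}
\begin{proof}
Write $A$, $X_0$, and $X_1$ for $A(F)$, $X_0(F)$, and $X_1(F)$. An edge inside $A$ is live at both endpoints, and an edge to a closed node is not live. So exactly the edges of $X(F)$ survive in an XOR over $A$. If $|X_1|>|X_0|/100$, then $X_1$ forms at least a $1/101$ fraction of $X(F)$. By Lemma~\ref{lem:sample}, Step~2(b) then selects an edge w.h.p.\ if it is reached.

Now let $|X_1|\le|X_0|/100$, so that $X_0\ne\emptyset$. If $S$ and $O$ are the sets of visited and of open nodes, then $X_0=E(A,V\setminus S)$ and $X_1=E(A,O\setminus A)$. Hence~\eqref{eq:accurate} applies to both sets. Let $j$ be the smallest index with $\mu:=2^{-j}|X_0|\le200\lambda$, and put $X_0'=X_0\cap P_j$ and $X_1'=X_1\cap P_j$. We claim that
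\[
0<|X_0'|\le401\lambda\le\kappa^2\qquad\text{and}\qquad|X_1'|\le0.07|X_0'| .
\]
For $j=0$ this is immediate, because $P_0$ contains all pairs. For $j>0$ we have $\mu>100\lambda$. Then~\eqref{eq:accurate} gives $0.49\mu\le|X_0'|\le401\lambda$ and $|X_1'|\le0.02\mu+\lambda\le0.03\mu$, which proves the claim.

By Lemma~\ref{lem:structure}(iii), $X_0'$ has maximum degree at most $k\le\kappa$. Take $i,i'$ from Lemma~\ref{lem:grid} for $X_0'$. In the table $(j,i,i')$, the set $X'=X_0'\cup X_1'$ occupies at least $0.97|X_0'|\ge0.9|X'|$ cells. Therefore, at least $0.8|X'|$ cells contain exactly one edge of $X'$. In the XOR of the stored tables these cells hold names of edges in $X(F)$, and at most $|X'|$ cells are nonzero. Since Sample uses fresh random bits, Lemma~\ref{lem:sample} shows that Step~2(a) selects an edge, w.h.p.
\end{proof}

With this lemma in hand we can prove correctness.

\begin{lemma}\label{lem:correct}
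Algorithm~\ref{alg:explore} visits exactly $\min\{s,n\}$ nodes, w.h.p.
\end{lemma}
\begin{proof}
Each iteration visits a new node, merges two fragments, or finishes a fragment. There is at most one merge and one finish per center, so there are at most $3s$ iterations. By Lemma~\ref{lem:progress} and a union bound, a fragment is marked as finished only if $X(F)=\emptyset$.

Such a fragment never changes again. No node joins one of its centers, because all neighbors of these centers have already been processed. No other fragment merges with it, because the merging edge would belong to $X(F)$.

If the algorithm ends with fewer than $s$ visited nodes, then all fragments are finished. So no open node has an unvisited neighbor, and neither has any closed node. Since $G$ is connected, all nodes are visited.
\end{proof}

It remains to count the messages.

\begin{lemma}\label{lem:cost}
Algorithm~\ref{alg:explore} sends $\tO(s^{3/2})$ messages, w.h.p.
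\end{lemma}
\begin{proof}
We begin with the calls of Process. A center makes at most $s$ probes, since it probes distinct nodes and all of them are visited afterwards. The other nodes make at most $2s$ runs of at most $q$ probes each. By Lemma~\ref{lem:structure}(i), there are $\tO(sk)$ probes. A closed node makes as many announcements as it made probes, and each announcement causes at most one update of $O(1)$ messages. Each open node sends its tables once, using $\tO(w)=\tO(k)$ messages.

Next consider Step~2. By Lemmas~\ref{lem:structure}(i) and~\ref{lem:backbone}, every backbone has $\tO(k)$ nodes. So Step~2(a), together with moving the token to the selected edge and back, costs $\tO(k)$ messages in each of the at most $3s$ iterations. An execution of Step~2(b), a merge (including the update of the root and the backbone), and a search for an unfinished fragment cost $\tO(s)$ messages each. Every execution of Step~2(b) is followed by a merge or a finish, and every search but the first follows a finish. Hence these operations occur $\tO(k)$ times. The total is $\tO(sk)=\tO(s^{3/2})$.
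\end{proof}

The two preceding lemmas give the following theorem.

\begin{theorem}\label{thm:explore}
For every connected graph, every root $r$, and every $2\le s\le2U$, Explore$(r,s)$ builds a tree on $\min\{s,n\}$ nodes with $\tO(s^{3/2})$ messages, w.h.p. Only $r$ has to be awake initially. At most one message is in transit at any time, so the execution is determined by the random bits and does not depend on the delays.
\end{theorem}

\section{A Lower Bound for Masked Matchings}\label{sec:lower}

All our lower bounds come from one communication problem. The notation of this section is independent of that of Section~\ref{sec:explore}.

\medskip\noindent\textbf{The masked matching problem.}
Let $t$ and $B\ge101$ be integers. There are two \emph{sides} $L$ and $R$. Each consists of $t$ \emph{groups} of $B$ nodes, and the groups of each side are indexed by $[t]$. A random instance is generated as follows.
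\begin{enumerate}
\item Independently in each group, one uniformly random node becomes a \emph{mask}. We write $\tau$ for this choice. All other nodes are \emph{plain}. Each side has $N=(B-1)t\ge100t$ plain nodes.
\item Each plain node is joined to each mask of the opposite side independently with probability $1/2$. We call these edges \emph{mask edges}.
\item A uniformly random matching $Z$ with $t$ edges is added between the plain nodes of $L$ and the plain nodes of $R$.
\end{enumerate}
Every node is a player. Its input is its neighborhood, written as a $0$-$1$ vector indexed by the opposite side. There is also a \emph{coordinator}. The coordinator and the masks know $\tau$. A plain player knows only its own identity, its input, and that it is plain. The coordinator must output a set $W$ of at most $N/100$ plain nodes that contains an endpoint of every edge of $Z$.

In one \emph{step} of a protocol, the coordinator chooses a player, sends it a bit, and receives a bit in reply. A player sees only its own steps, which form its \emph{local transcript}. The \emph{cost} of a protocol is the maximum number of steps. We measure the success probability over the random instance, so by averaging it suffices to consider deterministic protocols.

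For a plain player $u$ and a local transcript $\pi$, let $S_u(\pi)$ be the set of all $0$-$1$ vectors on which $u$ gives the replies in $\pi$ to the bits that it receives in $\pi$. (We define the replies arbitrarily on vectors that never occur.) These sets do not depend on $\tau$.

\medskip
Our first goal is to show that a short local transcript can rule out few additional neighbors, once the edges to a few random masks are left unspecified. For a set $S$ of $0$-$1$ vectors, a vector $x$, and a set $K$ of coordinates, let
\[
S[x,K]=\{y\in S: y\text{ agrees with }x\text{ outside }K\}.
\]
Let $x^v$ be $x$ with coordinate $v$ flipped. A coordinate $v\notin K$ is \emph{critical} for $(S,x,K)$ if
\[
|S[x^v,K]|<\tfrac14\,|S[x,K]| .
\]
For a sequence $v_1,\dots,v_k$ of distinct coordinates, let $\crit(S,x)$ be the number of $r\in[k]$ such that $v_r$ is critical for $(S,x,\{v_1,\dots,v_{r-1}\})$. Put $\theta=\sqrt{10}/3$, so that $\ln\theta>1/20$.

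\begin{lemma}\label{lem:cube}
Let $Q$ be a subcube with free coordinates $v_1,\dots,v_k$. For every set $S$,
\[
\sum_{x\in S\cap Q}\theta^{\crit(S,x)}\le\sqrt{2^k|S\cap Q|}\le2^k .
\]
\end{lemma}
\begin{proof}
We use induction on $k$. For $k=0$ we have $|S\cap Q|\in\{0,1\}$, and the claim holds. For $k\ge1$, split $Q$ into $Q_0$ and $Q_1$ according to coordinate $v_k$, and let $s_b=|S\cap Q_b|$. For $x\in Q_b$ we have $S[x,\{v_1,\dots,v_{k-1}\}]=S\cap Q_b$. So $v_k$ is critical at $x$ exactly if $s_{1-b}<s_b/4$.

If we ignore the contribution of $v_k$ to $\crit$, then by induction the sum is at most $2^{(k-1)/2}(\sqrt{s_0}+\sqrt{s_1})$. If $v_k$ is never critical, the claim follows from $\sqrt{s_0}+\sqrt{s_1}\le\sqrt{2(s_0+s_1)}$. Otherwise $v_k$ contributes a factor of at most $\theta$, and one of $s_0,s_1$ is more than four times the other. In that case
\[
\sqrt{s_0}+\sqrt{s_1}\le\tfrac{3}{\sqrt5}\sqrt{s_0+s_1}=\theta^{-1}\sqrt{2(s_0+s_1)},
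\]
and the claim follows again.
\end{proof}

Lemma~\ref{lem:cube} will show that few masks are critical, because the input of a plain player is uniform on the mask coordinates. The next lemma transfers this to the other coordinates. It uses the fact that a short transcript says little about where the masks are.

Let $k=\lfloor\sqrt t\rfloor$. Independently of the instance, choose $r\in[k]$ uniformly and then a uniform set $J\subseteq[t]$ of size $r-1$. Let $K$ be the set of masks, on both sides, of the groups with index in $J$. For a plain node $u$, let $x_u$ be the vector of its mask edges; this is its input unless $u$ is matched by $Z$. A group of the opposite side is \emph{empty} for $u$ if $x_u$ is zero on that group. In $S[x_u,K]$, only the part of $K$ on the side opposite to $u$ is relevant.

Let $D_u(S)$ be the number of nodes $v$ that are critical for $(S,x_u,K)$ and lie in a group that is empty for $u$ and has its index outside $J$. A maximum over an empty range is taken to be $0$.

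\begin{lemma}\label{lem:critical}
Fix the masks on one side and a plain node $u$ of that side. Let $\mathcal S$ be a fixed family of sets, and let $\Lambda=\ln(1+|\mathcal S|)$. Then
\[
\E\Big[\max_{S\in\mathcal S:\,x_u\in S}\E_J[D_u(S)]\Big]\le Bt\left(\frac{20\Lambda}{k}+\sqrt{\frac{\Lambda}{2k}}\right),
\]
where the outer expectation is over $x_u$ and the masks of the opposite side.
\end{lemma}
\begin{proof}
Write $x=x_u$. All groups below are on the side opposite to $u$, and all maxima range over the sets $S\in\mathcal S$ that contain $x$. Conditioned on $x$, the masks of different groups are independent, and the mask of an empty group is uniform in that group.

Let $\gamma=(g_1,\dots,g_k)$ be a sequence of distinct groups, with masks $v_1,\dots,v_k$. If $g_r$ is empty, let $y_r$ be the fraction of the nodes of $g_r$ that are critical for $(S,x,\{v_1,\dots,v_{r-1}\})$. Otherwise let $y_r=0$. Put $Y_\gamma(S)=\frac1k\sum_{r}y_r\in[0,1]$. For uniform $\gamma$ and $r$, the set $\{g_1,\dots,g_{r-1}\}$ is distributed as $J$, and $g_r$ is uniform outside it. Hence
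\begin{equation}\label{eq:DY}
\E_J[D_u(S)]\le Bt\cdot\E_\gamma[Y_\gamma(S)].
\end{equation}

We first bound the conditional means for a fixed $\gamma$. Given $x$ and $v_1,\dots,v_{r-1}$, the mask $v_r$ of an empty group is critical with probability exactly $y_r$. So $\E[Y_\gamma(S)\mid x]\le\E[\crit(S,x)\mid x]/k$, where $\crit$ refers to $v_1,\dots,v_k$. Now condition instead on the masks and on the coordinates of $x$ outside $\{v_1,\dots,v_k\}$. Then $x$ is uniform on a subcube. Summing Lemma~\ref{lem:cube} over $\mathcal S$ gives $\E[\theta^{\max_S\crit(S,x)}]\le1+|\mathcal S|$. By Jensen's inequality, $\E[\max_S\crit(S,x)]\le20\Lambda$. Therefore
\begin{equation}\label{eq:mean}
\E\Big[\max_S\E[Y_\gamma(S)\mid x]\Big]\le\frac{20\Lambda}{k}.
\end{equation}

Next we bound the deviations, by averaging over disjoint sequences as Hoeffding~\cite{Hoe63} does for U-statistics. Since $k^2\le t$, we can fix $k$ pairwise disjoint sequences $\gamma_1,\dots,\gamma_k$. Let $\bar Y(S)=\frac1k\sum_lY_{\gamma_l}(S)$. For fixed $x$ and $S$, the $k$ terms depend on the masks of disjoint sets of groups, so they are independent. By Hoeffding's lemma, $\Delta(S)=\bar Y(S)-\E[\bar Y(S)\mid x]$ satisfies $\E[e^{\beta\Delta(S)}\mid x]\le e^{\beta^2/(8k)}$ for all $\beta>0$. Summing over $S$ and applying Jensen's inequality gives
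\[
\E\Big[\max_S\Delta(S)\;\Big|\;x\Big]\le\inf_{\beta>0}\Big(\frac\Lambda\beta+\frac\beta{8k}\Big)=\sqrt{\frac\Lambda{2k}}.
\]
Together with~\eqref{eq:mean}, this shows $\E[\max_S\bar Y(S)]\le20\Lambda/k+\sqrt{\Lambda/(2k)}$.

Finally, $\E_\gamma[Y_\gamma(S)]$ is the average of $\bar Y(S)$ over all choices of $\gamma_1,\dots,\gamma_k$. A maximum of averages is at most the average of the maxima, so the lemma follows from~\eqref{eq:DY}.
\end{proof}

For the next two lemmas, fix a deterministic protocol of cost at most $10^{-9}t^{3/2}$, and let $t$ exceed a sufficiently large absolute constant. Let $\Pi$ be the full transcript, and let $S_u$ be the set $S_u(\pi)$ for the local transcript $\pi$ of $u$ in $\Pi$. The set $J$ exists only in the analysis, so it is independent of the instance and of $\Pi$.

A pair of plain nodes $u\in L$, $v\in R$ is \emph{free} if
\begin{itemize}
\item neither node is matched by $Z$ or contained in $W$, and
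\item $v$ is not critical for $(S_u,x_u,K)$, and $u$ is not critical for $(S_v,x_v,K)$.
\end{itemize}
Let $C=\lfloor t/1000\rfloor$. An outcome is \emph{good} if the output is correct, the players in $K$ take part in at most $C$ steps in total, and there are at least $N^2/10$ free pairs. We show that most correct outcomes are good, and then that good outcomes are rare.

\begin{lemma}\label{lem:goodLikely}
The probability that the output is correct but the outcome is not good is at most $1/10$.
\end{lemma}
\begin{proof}
Each mask lies in $K$ with probability at most $k/t$. So the expected number of steps involving $K$ is at most $10^{-9}t$, and this number exceeds $C$ with probability at most $10^{-6}$.

Call a pair of plain nodes $u\in L$, $v\in R$ a \emph{candidate} if the group of each is empty for the other. Given $\tau$, each pair is a candidate with probability $1/4$. This event depends on two potential mask edges, which it shares with fewer than $2B$ other pairs. The number of candidates thus has mean $N^2/4$ and variance at most $2BN^2$. By Chebyshev's inequality, it is below $N^2/5$ with probability at most $800B/N^2\le1/100$.

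Let $d=\lfloor10^{-8}k\rfloor$. Call a plain player \emph{heavy} if it takes part in more than $d$ steps. There are at most $10^{-9}t^{3/2}/(10^{-8}k)\le t$ heavy players. Remove all candidates that contain a node that is matched, is heavy, lies in $W$, or lies in a group with index in $J$. If the output is correct, the number of such plain nodes is at most
\[
2t+t+\frac N{100}+\frac{2kN}{t}\le\frac N{20}.
\]
So at most $N^2/20$ candidates are removed.

For a plain player $u$, let $\mathcal S_u$ be the family of the sets $S_u(\pi)$ over all $\pi$ with at most $d$ steps. We have $1+|\mathcal S_u|\le4^{d+1}$, so $\Lambda\le2d\le2\cdot10^{-8}k$ for this family. If $u$ is neither matched nor heavy, then $S_u\in\mathcal S_u$ and $x_u\in S_u$. Since $S_u$ does not depend on $J$, Lemma~\ref{lem:critical} shows that the sum of $D_u(S_u)$ over all such $u$ has expectation at most
\[
2N\cdot Bt\cdot(4\cdot10^{-7}+10^{-4})\le N^2/1000 .
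\]
Hence this sum exceeds $N^2/20$ with probability at most $1/50$. Every remaining candidate that is not free is counted in this sum.

Outside the three bad events, whose probabilities add up to less than $1/10$, a correct outcome has at least $N^2/5-N^2/20-N^2/20=N^2/10$ free pairs and is good.
\end{proof}

\begin{lemma}\label{lem:goodRare}
Let $\ell=\lfloor t/640\rfloor$. The probability of a good outcome is at most $2^{C-\ell}$.
\end{lemma}
\begin{proof}
Condition on $\tau$, on $J$, and on all mask edges at masks outside $K$. Let $\mathcal A$ be the set of all choices $\alpha$ for the mask edges at $K$. Let $M_i=\binom Ni^2\,i!$ be the number of matchings with $i$ edges between the plain nodes of the two sides. The pair $(\alpha,Z)$ is uniform among $|\mathcal A|M_t$ possibilities. Criticality does not depend on the coordinates of $x_u$ in $K$. So the free pairs, and whether the outcome is good, are determined by $(\Pi,Z)$. Call $(\Pi,Z)$ good if it arises from a good outcome.

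For any matching $Z'$ between the plain nodes of the two sides, let $\Cons(\Pi,Z')$ be the set of $\alpha\in\mathcal A$ such that, in the graph given by $\alpha$, $Z'$, and the fixed edges, the input of every \emph{plain} player $u$ lies in $S_u$. No condition is placed on the players in $K$. An outcome $(\alpha,Z)$ with transcript $\Pi$ has $\alpha\in\Cons(\Pi,Z)$. Hence
\begin{equation}\label{eq:good}
\Pr[\text{good}]\le\frac{\Sigma}{|\mathcal A|M_t},\qquad\text{where }\Sigma=\sum_{(\Pi,Z)\text{ good}}|\Cons(\Pi,Z)| .
\end{equation}

Each potential edge at $K$ has exactly one plain endpoint. So $\Cons(\Pi,Z')$ is a product set with one factor for each plain player $u$. This factor has size $|S_u[x_u,K]|$ if $u$ is unmatched in $Z'$, and size $|S_u[x_u^v,K]|$ if $Z'$ matches $u$ to $v$. It follows that, for every matching $Y$ consisting of $\ell$ free pairs,
\[
|\Cons(\Pi,Z\cup Y)|\ge16^{-\ell}\,|\Cons(\Pi,Z)| .
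\]
A pair shares a node with at most $2N$ pairs, and $2\ell N\le N^2/20$. So a good $(\Pi,Z)$ admits at least $(N^2/20)^\ell/\ell!$ such matchings $Y$. Consider all quadruples $(\Pi,Z,Y,\alpha')$ in which $(\Pi,Z)$ is good, $Y$ is such a matching, and $\alpha'\in\Cons(\Pi,Z\cup Y)$. Their number is at least
\begin{equation}\label{eq:quadruples}
\Sigma\cdot\frac{(N^2/320)^\ell}{\ell!}.
\end{equation}

Let $\sigma\in\{0,1\}^C$ list the replies of the players in $K$ in the order in which they occur in $\Pi$, padded with zeros. We claim that $(\sigma,Z\cup Y,\alpha')$ determines the quadruple. Run the coordinator and answer it as follows. For a player in $K$, use the next bit of $\sigma$. For any other mask, follow the protocol on its input, which is fixed. For a plain player $u$, follow the protocol on the input given by $\alpha'$, $Z\cup Y$, and the fixed edges; this input lies in $S_u$. By induction on the steps, the resulting transcript is $\Pi$. From $\Pi$ we obtain $W$. Every edge of $Z$ meets $W$ because the output is correct, and no edge of $Y$ meets $W$ because its pairs are free. So $W$ separates $Z\cup Y$ into $Z$ and $Y$, which proves the claim.

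Thus~\eqref{eq:quadruples} is at most $2^CM_{t+\ell}|\mathcal A|$. For $t\le i<t+\ell$ we have $M_{i+1}/M_i=(N-i)^2/(i+1)\le N^2/t$. With~\eqref{eq:good} we obtain
\[
\Pr[\text{good}]\le2^C\Big(\frac{N^2}t\Big)^{\ell}\,\ell!\,\Big(\frac{320}{N^2}\Big)^{\ell}\le2^C\Big(\frac{320\ell}t\Big)^\ell\le2^{C-\ell}.
\]
This holds for every value of the conditioning.
\end{proof}

By Lemmas~\ref{lem:goodLikely} and~\ref{lem:goodRare}, the protocol succeeds with probability at most $1/10+2^{C-\ell}$, which is less than $1/2$ for large $t$. We have proved the following theorem.

\begin{theorem}\label{thm:masked}
For all sufficiently large $t$ and all $B\ge101$, every protocol that solves the masked matching problem with probability at least $1/2$ has cost more than $10^{-9}t^{3/2}$.
\end{theorem}

\section{Applications}\label{sec:app}

We now derive the results of Section~\ref{sec:results} from Theorems~\ref{thm:explore} and~\ref{thm:masked}.

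Each lower bound turns a masked matching instance with constant $B$ into a network with $n=\Theta(t)$ nodes. Every network node is run by a player or by the coordinator, who must know the identifiers of that node's neighbors. A player runs the copies of its own node, and the coordinator runs all auxiliary nodes. Identifiers from $[2n]$ are assigned to all potential nodes in advance, independently of the instance. Each network has an auxiliary node called the \emph{hub}. To obtain exactly $n$ nodes, we take $t$ as large as possible and attach the remaining $O(1)$ nodes to the hub as leaves.

The following standard simulation removes the clock (cf.~\cite{IW10,PPS20}).

\begin{lemma}\label{lem:simulation}
For fixed random bits, a protocol of cost $O((M+n)\log(nT))$ can simulate a synchronous algorithm until round $T$ has ended or more than $M$ messages have been sent, and then collect $O(\log n)$ output bits from every node.
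\end{lemma}
\begin{proof}
For each node, the coordinator keeps the next round up to $T$, if there is one, in which the node would send a message if it received nothing further. It first asks for all these values. It then repeatedly advances to the smallest one, collects the messages of that round, delivers them together with the round number, and asks the senders and receivers for their new values. The cost is $O(\log(nT))$ per node and per message.
\end{proof}

In each reduction below, the network is connected with probability $1-o(1)$, and a successful execution gives the coordinator a correct set $W$. An $(M,T)$-algorithm then yields, for some choice of its random bits, a protocol with success probability at least $2/3-o(1)\ge1/2$. Theorem~\ref{thm:masked} and Lemma~\ref{lem:simulation} imply
\begin{equation}\label{eq:bound}
M+n=\Omega\left(\frac{n^{3/2}}{\log(nT)}\right).
\end{equation}
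In particular, $M=\Omega(n^{3/2}/\log n)$ if $T=\poly(n)$. By Section~\ref{sec:model}, the same holds for asynchronous algorithms.

\subsection{Wake-Up, Broadcast, Leader Election, and MST}\label{sec:wakeup}

If only one node is woken by the adversary, it can run Explore with $s=2,4,8,\dots$ until fewer than $s$ nodes are visited. With several such nodes, we eliminate competitors between the doublings, in the spirit of~\cite{KKM90}. Conflicts are resolved by the wait-die locking rule~\cite{RSL78}.

Every node woken by the adversary becomes a \emph{candidate} and enters phase~$1$. For each phase, every node has a lock, which is free, held by a candidate, or final. In phase $i$, a candidate $r$ does the following.

\medskip\noindent\textbf{Step 1:} It runs Explore$(r,2^i)$. Each pair $(r,i)$ uses its own variables and random bits at all nodes, so different explorations do not interact.

\medskip\noindent\textbf{Step 2:} Its token tours the exploration tree and takes every free phase-$i$ lock. At a lock held by a smaller identifier, the token waits until the lock changes and then tries again. At a lock that is final or held by a larger identifier, $r$ gives up: it releases its phase-$i$ locks in another tour and ceases to be a candidate.

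\medskip\noindent\textbf{Step 3:} If $r$ has obtained all locks of its tree, it \emph{wins} the phase and makes them final in another tour. If the tree has fewer than $2^i$ nodes, $r$ becomes the leader and announces this along the tree. Otherwise it enters phase $i+1$.

\begin{lemma}\label{lem:locks}
Suppose that all explorations terminate. If some candidate enters phase $i$, then some candidate wins it. The trees of the winners of phase $i$ are pairwise disjoint.
\end{lemma}
\begin{proof}
A winner never releases a lock, which gives disjointness. A token waits only for smaller identifiers, and a candidate takes each lock at most once. So, by induction on the identifier, every candidate that enters phase $i$ eventually wins or gives up. The largest candidate that ever enters phase $i$ gives up only at a final lock, and in that case another candidate has won.
\end{proof}

By a union bound, w.h.p.\ the conclusion of Theorem~\ref{thm:explore} holds for all pairs $(r,i)$ with $r\in V$ and $2^i\le2n$. This event depends only on the random bits, and not on the adversary. Assume that it holds.

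A phase with $2^i\le n$ has at least one and at most $n/2^i$ winners, and all of them continue. In the first phase with $2^i>n$, every exploration tree spans $G$. So this phase has exactly one winner, which becomes the leader. At most $n/2^{i-1}$ candidates enter phase $i$, and Steps~2 and~3 cost $O(2^i)$ messages per candidate. The total number of messages is
\[
\sum_{i:\,2^i\le2n}\frac n{2^{i-1}}\cdot\tO(2^{3i/2})=\tO(n^{3/2}).
\]
The leader's tree can be used to broadcast and to make $n$ known, after which Theorem~\ref{thm:mk} applies. We obtain the following theorem.

\begin{theorem}\label{thm:wakeUpper}
In the asynchronous \KTOne{} CONGEST model with adversarial wake-up, the following problems can be solved with $\tO(n^{3/2})$ messages, w.h.p.: wake-up, broadcast, leader election, ST, and MST with weights from $[\poly(n)]$. For the first four problems, this holds even if the adversary knows all random bits in advance.
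\end{theorem}

Some message is in transit at all times between the first wake-up and the election, since otherwise the adversary could stall the algorithm by waking no further node. So in a synchronous network, wake-up is completed within $\tO(n^{3/2})$ rounds, and the algorithm belongs to the class covered by our lower bound.

For the lower bound, take an instance with $B=101$. The network contains the plain nodes of $L$, the masks of $R$, and the $t$ nodes of $R$ that are matched by $Z$, with all edges of the instance between them. We add a hub that is adjacent to all plain nodes of $L$ and all masks of $R$. The matched nodes of $R$ are thus leaves, and the network is connected and has diameter at most $4$. Only the hub is awake initially.

The coordinator runs the leaves in $R$, although it does not know them in advance. This is possible because such a leaf does nothing before it receives a message, and its only neighbor is the sender of that message. Let $W$ be the set of plain nodes of $R$ to which a message is sent. If all nodes wake up, then $W$ meets every edge of $Z$ and has size $t=N/100$. So~\eqref{eq:bound} applies.

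\begin{theorem}\label{thm:wakeLower}
In the \KTOne{} CONGEST model, every wake-up algorithm with success probability at least $2/3$ that is asynchronous or runs for $\poly(n)$ rounds requires $\Omega(n^{3/2}/\log n)$ messages. This holds for graphs of diameter at most $4$ with one initially awake node. Consequently, under adversarial wake-up, all five problems in Theorem~\ref{thm:wakeUpper} have message complexity $\tilde\Theta(n^{3/2})$ for such algorithms.
\end{theorem}

\subsection{Breadth-First Search}\label{sec:bfs}

From here on, all nodes start simultaneously. Take the whole instance with $B=101$ and add a path $r,r',r''$, where $r$ is the root and $r''$ is the hub. Join $r$ to all plain nodes of $L$. Join $r''$ to all masks and to all plain nodes of $R$. Every player knows its new neighbor. The network is connected and has diameter at most $4$.

The nodes at distance $1$ from $r$ are $r'$ and the plain nodes of $L$. So a plain node of $R$ has distance $2$ if it is matched by $Z$, and distance $3$ otherwise. Likewise, it is matched exactly if its parent in a BFS tree is a plain node of $L$. From the distances or from the parents, the coordinator therefore obtains the set $W$ of the $t$ matched nodes of $R$. Now~\eqref{eq:bound} gives the following theorem.

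\begin{theorem}\label{thm:bfs}
In the \KTOne{} CONGEST model with simultaneous start, computing a BFS tree or the distances from a given root requires $\Omega(n^{3/2}/\log n)$ messages, even on graphs of diameter at most $4$. This holds for every algorithm with success probability at least $2/3$ that is asynchronous or runs for $\poly(n)$ rounds.
\end{theorem}

\subsection{MIS, Maximal Matching, and Vertex Cover}\label{sec:mis}

In both networks of this section the hub is adjacent to all masks. With probability at least $1-2N2^{-t}$, every plain node has a mask neighbor. In that case the network is connected and has diameter at most $4$.

For MIS, take two identical copies of an instance with $B=101$, as in~\cite{AKO20}. Join every mask of the first copy to every mask of the second copy, and add the hub. The masks know their new neighbors because they know $\tau$. Let $I$ be an MIS. Since $I$ is independent, one of the copies has no mask in $I$. Let $W$ be the set of plain nodes of that copy that are not in $I$. By independence, $W$ meets every edge of $Z$. By maximality, each node of $W$ has a neighbor in $I$, and this neighbor can only be its partner in $Z$. Hence $|W|=t=N/100$.

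For an $\alpha$-approximation of minimum vertex cover, take one instance with $B=\lceil400\alpha\rceil+1$ and add the hub. The hub, the $2t$ masks, and one endpoint of each edge of $Z$ form a vertex cover of size at most $4t$. So the plain nodes of an $\alpha$-approximate cover form a set $W$ that meets every edge of $Z$ and has size at most $4\alpha t\le N/100$. The endpoints of a maximal matching are a $2$-approximate vertex cover, so maximal matching is covered as well. By~\eqref{eq:bound} we have the following theorem.

\begin{theorem}\label{thm:mis}
In the \KTOne{} CONGEST model with simultaneous start, each of the following problems requires $\Omega(n^{3/2}/\log n)$ messages, even on graphs of diameter at most $4$: MIS, maximal matching, and $\alpha$-approximate minimum vertex cover for any constant $\alpha\ge1$. This holds for every algorithm with success probability at least $2/3$ that is asynchronous or runs for $\poly(n)$ rounds.
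\end{theorem}

The proofs of Theorems~\ref{thm:bfs} and~\ref{thm:mis} never use that messages travel along edges of the input graph. Both theorems therefore also hold in the congested clique, where any two nodes can communicate directly.

\section{Conclusion}\label{sec:conc}

We have shown that waking up a network takes $\tilde\Theta(n^{3/2})$ messages in the \KTOne{} CONGEST model. The algorithm uses the small backbone of a danner to store and query sketches. The instance that is hardest for this algorithm also shows that BFS, MIS, and maximal matching cannot be solved with a near-linear number of messages in polynomial time.

Several questions remain. First, our lower bounds for BFS and MIS are a factor of about $\sqrt n$ below the cost of flooding and of Luby's algorithm, and we do not determine the right exponent for these problems. Second, our explorations are serial, and it would be interesting to know how fast wake-up can be with $\tO(n^{3/2})$ messages. Third, the objects of Lemmas~\ref{lem:expander} and~\ref{lem:system} are found by exhaustive search; explicit replacements would make the local computation efficient. Finally, our bounds are tight as functions of $n$, but we do not know whether wake-up requires about $m$ messages for every $m\le n^{3/2}$.

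\end{document}
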